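# Torsion-free CAT(0) groups with planar boundary are virtually 3-manifold groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a virtually torsion-free group acting geometrically on a CAT(0) space $X$. We prove that $\partial X$ embeds in $S^2$ if and only if $G$ is virtually the fundamental group of a compact aspherical 3-manifold. This establishes the CAT(0) Cannon conjecture for such groups, and shows that planarity of the boundary does not depend on $X$. The recent solution of Cannon's conjecture for hyperbolic groups is used once, as a black box.

## 1. Introduction

Dani, Haulmark and Walsh [DHW] state the following conjecture. If a CAT(0) group has a planar visual boundary, then all its visual boundaries are planar and it is virtually the fundamental group of a compact 3-manifold. Banerjee and Schreve [BS] ask for an aspherical 3-manifold, and show that the analogue for boundaries in $S^n$ fails for every $n\ge3$, already for torsion-free groups.

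**Previous results.** A 2026 preprint of OpenAI [OA] proves Cannon's conjecture: a hyperbolic group with boundary $S^2$ acts geometrically on $\mathbb H^3$. By work of Kapovich–Kleiner [KK1] and Haïssinsky [Ha], the planar conjecture follows for torsion-free hyperbolic groups. By Groves–Manning–Sisto [GMS, Corollary 1.4], it also follows that a group which is hyperbolic relative to a nonempty family of free abelian subgroups, with Bowditch boundary $S^2$, is Kleinian.

Much less was known without hyperbolicity assumptions. Ruane [Ru] treated boundaries that are circles or suspensions of Cantor sets. Kapovich and Kleiner [KK2] proved that a CAT(0) Poincaré duality group of dimension 3 is hyperbolic or contains $\mathbb Z^2$. Evidence from Coxeter groups is in [DHW]. Schreve and Stark [SS] showed that containing a nonplanar graph in the boundary is *not* a group invariant.

**Theorem A.** *Let $G$ be a virtually torsion-free group acting geometrically on a proper CAT(0) space $X$. The following are equivalent.*

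1. *$\partial X$ embeds in $S^2$.*
2. *$G$ is virtually the fundamental group of a compact aspherical 3-manifold, possibly with boundary.*
3. *Every CAT(0) boundary of $G$ embeds in $S^2$.*

**Corollary B.** *Every CAT(0) Poincaré duality group of dimension 3 is the fundamental group of a closed aspherical 3-manifold.*

Corollary B is Wall's conjecture in dimension 3 for CAT(0) groups. Condition (2) implies that $G$ is virtually torsion-free. So the only part of the planar conjecture left open is whether a CAT(0) group with planar boundary must be virtually torsion-free.

The preprint [OA] is used only in Step 5 of Proposition 5.1. In particular, the following results do not depend on it: the implication (2)⇒(3), the structure theorem 4.6, and the fact that a torsion-free CAT(0) group with planar boundary is hyperbolic or contains $\mathbb Z^2$ (§3).

**Method.** The boundary need not be locally connected, and the action need not extend to $S^2$. We first show that planarity forces all flats to lie in a locally finite family of periodic *blocks* (§3). The blocks form trees, and $G$ is hyperbolic relative to the stabilizers of these trees (§4). The non-elementary pieces of the resulting JSJ decomposition are virtually Kleinian (§§5–6), and all the pieces can be glued in a finite cover (§7).

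The use of crossing flats is inspired by [KK2], and the use of flat sectors by [HK]. Doubling comes from [KK1], and the scheme of virtual gluing from [Ha, HL].

## 2. Preliminaries

Until §8, $G$ is torsion-free and we fix an embedding $Z=\partial X\subset S^2$. We write $\angle$ and $d_T$ for the angular and Tits metrics, $\mathcal N_r$ for closed neighbourhoods, and $\Lambda(A)\subset Z$ for the limit set of $A\subset X$. The endpoints of an axis of $a\ne1$ are $a^\pm$. To *recentre* a sequence of pointed configurations is to translate the base points into a compact set by group elements and pass to a convergent subsequence.

Suppose $X$ contains a 3-flat. Its boundary is all of $Z$. Hence the union of all 3-flats is the product of $\mathbb R^3$ with a bounded set, $G$ preserves a 3-flat, and $G$ is virtually $\mathbb Z^3$. **From now on $X$ has no 3-flat, and "flat" means 2-flat.**

We use the following standard facts.

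**(F1)** Points $\xi,\eta\in Z$ with $d_T(\xi,\eta)>\pi$ are joined by a line. If $x_n\to\xi$, $y_n\to\eta$ and the geodesics $[x_n,y_n]$ leave every compact set, then $d_T(\xi,\eta)\le\pi$. See [BH, II.9.21] and [Ba, III.3.1].

**(F2)** Consequently, if $g_nx_0\to\xi$, $g_n^{-1}x_0\to\eta$, and $z_n\to z$ in $Z$ with $d_T(z,\eta)>\pi$, then $g_nz_n\to\xi$.

**(F3)** An invariant family of closed subsets of $X$ is locally finite exactly when it has finitely many orbits and each member is cocompact under its stabilizer. If $H,H'$ act cocompactly on $B,B'$, then $H\cap H'$ acts cocompactly on $\mathcal N_r(B)\cap\mathcal N_r(B')$. The centralizer of an element acts cocompactly on each sublevel set of its displacement function.

**(F4)** Asymptotic cones of $X$ have geometric dimension at most 2 [Kl, Theorem C].

**(F5)** A *chord* of a Jordan curve $C\subset S^2$ is a connected set $J\subset S^2-C$ with $\bar J=J\cup\{p,p'\}$, where $p\neq p'$ lie on $C$. Two disjoint chords with linked ends lie on opposite sides of $C$.

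The parallel set of a line $\ell$ splits as $P(\ell)=Y\times\mathbb R$. By (F4), rescaled ultralimits of the spaces $Y$ are $\mathbb R$-trees, so these spaces are uniformly Gromov hyperbolic. Thus $\partial P(\ell)$ is the suspension of $\partial Y$. It is a union of *meridians* $m_w$, for $w\in\partial Y$, of length $\pi$, joining the *poles* $\ell(\pm\infty)$. For the angular metric it is the spherical suspension of a discrete set. Lines parallel to $\ell$, and elements with such axes, are *vertical*. We call $P(\ell)$ **thick** if $|\partial Y|\ge3$.

A **round circle** is the boundary of a flat. The round circles in $\partial P(\ell)$ are the unions of two meridians, and all flats with these boundaries lie in $P(\ell)$.

Parallel flats are a uniformly bounded distance apart. So the stabilizer of a round circle $C$ preserves a flat with boundary $C$, and is trivial, $\mathbb Z$, $\mathbb Z^2$ or the Klein bottle group. Its translation subgroup $A_C$ fixes $C$ pointwise. We call $C$ *periodic* if $A_C\cong\mathbb Z^2$.

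**Lemma 2.1.** *(a) Two distinct round circles meet in the empty set, an antipodal pair, or a possibly degenerate arc of length at most $\pi$.*

*(b) If $\ell,\ell'$ are nonparallel lines in a flat $F$, then $\partial P(\ell)\cap\partial P(\ell')=\partial F$.*

*Proof.* (a) For large $r$, $\partial F\cap\partial F'$ is the boundary at infinity of the plane convex set $F\cap\mathcal N_r(F')$.

(b) Let $\xi',\eta'$ be the endpoints of $\ell'$. Every $z\in\partial P(\ell')$ satisfies $\cos\angle(z,\xi')+\cos\angle(z,\eta')=0$. If $z\in\partial P(\ell)-\partial F$, let $s,t\in(0,\pi)$ be the angles from $\ell(\infty)$ to $z$ and $\xi'$. The same sum is then $\cos(s+t)+\cos(s+\pi-t)=-2\sin s\sin t\ne0$. ∎

**Lemma 2.2.** *The limit set of a union of flats is the closure of the union of their boundaries.*

*Proof.* Let $y_n\to\xi$, with $y_n$ in a flat $E_n$. Take an asymptotic cone at $x_0$ with scales $\lambda_n=d(x_0,y_n)$. The point $y=(y_n)$ lies in the limit flat $E$.

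The space of directions at $y$ has dimension 1, so every direction has an antipode in the circle of directions of $E$ [BL, Lemma 3.1]. Hence $[x_0,y]$ extends to a ray whose tail is a limit of rays $[y_n,\zeta_n)\subset E_n$. By uniqueness of asymptotic rays, this ray is the limit of $[x_0,\zeta_n)$. Along a subsequence, therefore, $d(y_n,[x_0,\zeta_n))=o(\lambda_n)$, and $\zeta_n\to\xi$. ∎

**Lemma 2.3.** *Let $P=Y\times\mathbb R$ be thick. Then $\partial Y$ embeds in $S^1$ so that $m_u,m_{u'}$ lie on opposite sides of $m_w\cup m_{w'}$ exactly when the two pairs are linked. The components of $S^2-\partial P$, called* lunes, *correspond to the components of $S^1-\partial Y$, called* gaps. *The lune of a gap $(w,w')$ is bounded by $m_w\cup m_{w'}$.*

*Proof.* Finitely many meridians cut $S^2$ into cyclically arranged discs. This defines a cyclic order on $\partial Y$ whose open intervals are open, and hence an order-preserving embedding in $S^1$. Each gap gives a lune.

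Conversely, let $z\notin\partial P$. Exhaust, by finite sets, a countable dense subset of $\partial Y$ containing all endpoints of gaps. At each stage $z$ lies between two consecutive meridians. The resulting nested intervals either stabilize at a gap or shrink to a point $w$. The latter is impossible. A curve made of two meridians close to $m_w$ is null-homotopic near $m_w$, so it cannot separate $z$ from the midpoint of a fixed other meridian. ∎

We also use the following dichotomy. A closed subset of $S^1$ on which a group acts minimally by homeomorphisms is $S^1$ or is totally disconnected. Indeed, the set of points with a neighbourhood homeomorphic to $\mathbb R$ is open and invariant.

## 3. Blocks

A round circle *crosses* $C$ if it has points on both sides of $C$.

**Lemma 3.1.** *Let $C$ be a round circle, and let $P\ne P'$ be thick parallel sets.*

*(a) If $C\subset\partial P\cap\partial P'$, then $\partial P-C$ and $\partial P'-C$ lie on opposite sides of $C$. So $C$ lies in the boundaries of at most two thick parallel sets.*

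*(b) If $C'$ crosses $C$, then both lie in the boundary of one thick parallel set.*

*(c) If $C\subset\partial P$, then $\partial P'$ lies in the closure of one side of $C$.*

*Proof.* (a) Take open meridians of $P$ and of $P'$ that are not in $C$. They are chords with linked ends, and they are disjoint by Lemma 2.1(b). Apply (F5).

(b) The intersection $C\cap C'$ is disconnected, so it is an antipodal pair. Take the corresponding parallel set.

(c) Otherwise some round circle $C'\subset\partial P'$ crosses $C$. Let $P''$ be given by (b). By Lemma 2.3, $C$ also crosses $C'$. Applying (a) to $C$ and to $C'$ gives $P=P''=P'$. ∎

**Proposition 3.2.** *The thick parallel sets form a locally finite family. The stabilizer $H$ of a thick $P=Y\times\mathbb R$ has a canonical normal subgroup $\langle f\rangle\cong\mathbb Z$, with $f$ vertical and acting trivially on $\partial P$. The group $H/\langle f\rangle$ is hyperbolic with boundary $\partial Y$, which is a circle or a Cantor set.*

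*Proof.* Fix $\delta$ large compared with the hyperbolicity constant. Let $Y_b\subset Y$ be the closed nonempty set of points within $\delta$ of all three sides of some ideal triangle. Call $Y_b\times\mathbb R$ the *branch set* of $P$.

*Step 1. The branch sets form a locally finite family.* Suppose that distinct $P_n$ have branch points in a compact set. After passing to a subsequence, the three flats over the sides of the triangles converge. Their boundaries form a theta curve $\Theta=m_1\cup m_2\cup m_3$ of meridians of a thick $P$. We may assume $P_n\ne P$.

The midpoint of $m_3$ is a limit of points of $\partial P_n$. So by Lemma 3.1(c), for large $n$ the set $\partial P_n$ misses the component of $S^2-\Theta$ bounded by $m_1\cup m_2$. It misses the other two components in the same way. Hence $\partial P_n\subset\Theta$, so $P_n$ and $P$ have the same poles. This is a contradiction.

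Thus there are finitely many orbits of thick parallel sets, and $H$ acts cocompactly on $Y_b\times\mathbb R$.

Let $H^+\le H$ be the subgroup fixing both poles, and write $\bar h$ for the isometry of $Y$ induced by $h$. Fix $y\in Y_b$, and choose $k_n\in H^+$ moving $(y,n)$ into a compact set. Along a subsequence the $k_n$ are distinct and the $\bar k_n$ converge. So $h_n=k_{n+1}^{-1}k_n$ satisfies $h_n\ne1$ and $\bar h_n\to\mathrm{id}$.

*Step 2. $H$ acts cocompactly on $P$.* Otherwise, recentring shortest segments to $Y_b$ gives a ray $\rho$ in $Y$ with $d(\rho(s),Y_b)=s$. Its endpoint $w$ is isolated in $\partial Y$, since points converging to $w$ would give points of $Y_b$ near $\rho(s)$ for arbitrarily large $s$. So $\bar h_nw=w$ for large $n$.

A loxodromic isometry of $Y$ fixes no isolated boundary point, because $|\partial Y|\ge3$. Hence $h_n$ is vertical, and its centralizer lies in $H$. Its displacement is bounded on $\rho\times\{0\}$, so by (F3) this ray has bounded image in $P/H$. This contradicts $d(\rho(s),Y_b)\to\infty$.

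Local finiteness now follows from (F3).

*Step 3.* By Step 2, $H^+$ is finitely generated. For $g\in H^+$, the commutators $[h_n,g]$ act trivially on the $\mathbb R$ factor and tend to the identity on $Y$. So they are eventually trivial, and $H^+$ has nontrivial centre.

A nontrivial central element has bounded displacement on $P$. It therefore fixes $\partial P$ pointwise and is vertical. Translation lengths are bounded below, so the centre is infinite cyclic, say $\langle f\rangle$. The group $H/\langle f\rangle$ acts geometrically on $\mathrm{Fix}(\bar f)$, whose boundary is $\partial Y$. It is a non-elementary hyperbolic group. So $\partial Y$ is perfect and minimal, and the dichotomy above applies. ∎

Call a flat *lonely* if it lies in no thick parallel set.

**Proposition 3.3.** *Only finitely many parallel classes of lonely flats meet a given compact set.*

*Proof.* Otherwise there is a convergent sequence of pairwise nonparallel lonely flats $F_n$. Fix $r$ larger than the distance between any two parallel flats. The convex function $d(\cdot,F_{n+1})$ is unbounded on $F_n$, but is less than $r$ on discs whose radii tend to infinity. Enlarge each disc concentrically until it touches the level $r$, and recentre at the point of contact.

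We obtain limit flats $E,E'$ such that $d(\cdot,E')\le r$ on a half-plane of $E$, with equality at some point. They are not parallel, and their boundaries share a half-circle. So $\partial E=m_w\cup m_{w'}$ and $\partial E'=m_w\cup m_{w''}$ in the boundary of a thick $P$.

Since $w$ is not isolated, one of the two pairs does not bound a gap. So one of the two circles crosses a round circle of $\partial P$. Crossing a fixed circle is an open condition. Hence the boundary of a translate of some $F_n$ crosses a round circle, contrary to Lemma 3.1(b). ∎

A **block** is either a thick parallel set, or the union of a parallel class of lonely flats. Blocks are closed and convex. They form a locally finite invariant family, and every flat lies in a block. Each block lies in a uniform neighbourhood of the union of its flats, and its stabilizer contains $\mathbb Z^2$. In particular, $G$ is hyperbolic or contains $\mathbb Z^2$.

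Join two distinct blocks by an edge if their boundaries share a round circle. Both blocks are then thick, and the circle is unique. A **cluster** $\kappa$ is a component of the resulting graph. Write $X_\kappa$ for the union of its blocks, $K_\kappa$ for its stabilizer, and $\Lambda_\kappa=\Lambda(X_\kappa)$.

The family $\{X_\kappa\}$ is locally finite, so $K_\kappa$ acts cocompactly on $X_\kappa$. By Lemma 2.2, $\Lambda_\kappa$ is the closure of the connected set $\bigcup_{B\in\kappa}\partial B$.

**Lemma 3.4.** *(a) Every cluster is a tree. Let an edge have circle $C$, and let $X_1,X_2$ be the unions of the blocks in its two half-trees. Then $\Lambda(X_i)\subset\bar D_i$, where $D_1,D_2$ are the two sides of $C$.*

*(b) Blocks in different clusters have disjoint boundaries.*

*Proof.* (a) By Lemma 3.1, the boundary of each thick block lies in exactly one $\bar D_i$. The two ends of the given edge lie on opposite sides. Any adjacent blocks on opposite sides share the circle $C$, so they are these two ends. Thus every edge separates its cluster. The statement about limit sets follows from Lemma 2.2.

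(b) If $\partial B\cap\partial B'\ne\emptyset$, then by (F3) some $a\ne1$ stabilizes both blocks. The pair $a^\pm$ lies on round circles $C\subset\partial B$ and $C'\subset\partial B'$. Either $C=C'$, or the parallel set of an axis of $a$ is a thick block whose boundary contains both circles. ∎

## 4. Relative hyperbolicity

For $\alpha\in Z$, let $\phi_\alpha^s$ be the 1-Lipschitz map that moves each point a distance $s$ towards $\alpha$. Suppose $0<\theta=\angle(\alpha,\beta)<\pi$, and put
$$\Phi_y(s,t)=\phi_\alpha^s\phi_\beta^t(y).$$
We regard $(s,t)$ as oblique Euclidean coordinates with angle $\theta$.

**Lemma 4.1.** *(a) If $\angle_{y_n}(\alpha,\beta)\to\theta$, then after recentring, the rays from $y_n$ to $\alpha$ and $\beta$ converge to the sides of a flat sector of angle $\theta$.*

*(b) For every $r$ there is a set $\Omega_r\subset X$, forward invariant under $\phi_\alpha$ and $\phi_\beta$, which every ray to $\alpha$ eventually enters, such that for $y\in\Omega_r$ the map $\Phi_y$ distorts distances on $[0,2r]^2$ by at most $1/r$.*

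*Proof.* Comparison angles at $y$ between the two rays lie in $[\angle_y(\alpha,\beta),\theta]$. In the limit they all equal $\theta$, which gives (a) by [BH, II.2.9]. Along rays to $\alpha$ or $\beta$, the angle $\angle_y(\alpha,\beta)$ increases to $\theta$ [BH, II.9.8]. So (b) follows from (a) by compactness, with $\Omega_r=\{y:\angle_y(\alpha,\beta)\ge\theta-\epsilon\}$ and $\epsilon$ small. ∎

**Lemma 4.2.** *Let $C$ be a periodic round circle, and let $\alpha\in C$. Let $Q$ be the parallel set whose poles are $\alpha$ and its antipode in $C$. Then $\partial Q$ contains a Tits neighbourhood of $\alpha$.*

*Proof.* Let $F$ be an $A_C$-invariant flat with boundary $C$, and let $\ell\subset F$ be a line ending at $\alpha$. There is a group $H_Q$ that fixes $\alpha$ and acts cocompactly on $Q$. If $Q$ is thick, use Proposition 3.2. Otherwise $\partial Q=C$, so $Q$ contains no ray normal to $F$ and lies in a bounded neighbourhood of $F$. In that case take $H_Q=A_C$.

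There are finitely many $H_Q$-orbits of thick blocks $B\ne Q$ sharing a flat with $Q$. None of them has $\alpha$ as a pole. Choose $0<\theta_0<\pi/2$ smaller than all angles between $\alpha$ and their poles. Suppose that $\theta=\angle(\alpha,\beta)<\theta_0$ and $\beta\notin\partial Q$.

Recentre at $\ell(t)$, as $t\to\infty$, using $A_C$. By Lemma 4.1(a), every point of the limit line is the vertex of a flat sector. These sectors are nested. Their union is a flat half-plane bounded by a line parallel to $\ell$, so it lies in $Q$. Hence for each $r$ we can choose $y\in\ell\cap\Omega_r$ such that the ray $\sigma$ from $y$ to $\beta$ satisfies $\sigma[0,r]\subset\mathcal N_{1/2}(Q)$.

The flow $\phi_\alpha$ does not increase the distance to $Q$, and $\beta\notin\partial Q$. So there is a first time $t_r>r$ at which $d(\phi_\alpha^r\sigma(t_r),Q)=1$. The chart $\Phi_{\sigma(t_r-r)}$ sends $(r,r)$ to a point at distance 1 from $Q$, and sends $\{s\ge r,\ t\le r\}$ into $\mathcal N_1(Q)$.

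Let $r\to\infty$, and recentre at the image of $(r,r)$ using $H_Q$. We obtain a flat $E\not\subset Q$. It contains a sector of angle $\pi-\theta$ which lies in $\mathcal N_1(Q)$ and has one side ending at $\alpha$.

Let $B$ be a block containing $E$. The convex set $B\cap\mathcal N_1(Q)$ is cocompact by (F3) and contains a sector, so it contains a flat $F'$. Then $F'\subset Q$, and $F'$ is not parallel to $E$. So $B$ is thick and $B\ne Q$. By Lemma 2.1(b),
$$\partial E\cap\partial Q=\partial E\cap\partial F'.$$
This set lies in one meridian of $B$, and it contains an arc of length $\pi-\theta$ ending at $\alpha$. Hence $\alpha$ is within $\theta$ of a pole of $B$, a contradiction. ∎

**Lemma 4.3.** *There is $R$ such that every geodesic segment with endpoints in some $X_\kappa$ lies in $\mathcal N_R(X_\kappa)$.*

*Proof.* Take an edge joining $P_1$ and $P_2$, with the notation of Lemma 3.4(a). Its circle $C$ is periodic by Proposition 3.2. Let $F$ be an $A_C$-invariant flat with boundary $C$.

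It suffices to show that all segments from $X_1$ to $X_2$ meet a fixed neighbourhood of $F$. Indeed, there are finitely many orbits of edges. A segment between two blocks will then pass uniformly close to each intermediate flat, and convexity of the blocks finishes the proof.

Put $Z_i=\{z\in Z:A_Cz\subset D_i\}$. These sets are disjoint and $A_C$-invariant. Each is an intersection of clopen subsets of $Z-C$. Since $A_C$ preserves $X_i$, we have $\Lambda(X_i)-C\subset Z_i$. We claim:

$(*)$ *Every $z\notin C$ at finite Tits distance from $\Lambda(X_1)$ lies in $Z_1\cup Z_2$.*

Follow a Tits path from $z$ to $\Lambda(X_1)$. If it misses $C$, then $z\in Z_1$. Otherwise, by Lemma 4.2, just before it first meets $C$ it lies in $\partial Q-C$ for a parallel set $Q\supset F$. This $Q$ is thick, so it is $P_1$ or $P_2$. This proves $(*)$.

A ray $\nu$ is *normal* if $d(\nu(t),F)=t$. Its endpoint is not in $C$. Let $V_i$ be the set of points $\nu(r)$, where $\nu$ is a normal ray ending in $Z_i$. For large $r$ we have $d(V_1,V_2)\ge2$, since otherwise recentring by $A_C$ gives a point of $Z_1\cap Z_2$. Fix such an $r$.

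For $y$ with $d(y,F)\ge r$, take the point at height $r$ on the shortest segment from $F$ to $y$, and let $\tau(y)$ be its distance to $V_1$. The function $\tau$ is continuous and $A_C$-invariant.

Suppose $d(y_n,F)\to\infty$, and recentre by $A_C$ at the projections of the $y_n$ to $F$. Then $y_n\to z\notin C$. If $z\in Z_1$ then $\tau(y_n)\to0$, and if $z\in Z_2$ then $\lim\tau(y_n)\ge2$. In particular, far from $F$ we have $\tau<1$ on $X_1$ and $\tau>1$ on $X_2$.

Now suppose that segments $[x_n,x_n']$ from $X_1$ to $X_2$ stay further and further from $F$. They contain points $y_n$ with $\tau(y_n)=1$. After recentring as above, $y_n\to z\notin C\cup Z_1\cup Z_2$ and $x_n\to\xi\in\Lambda(X_1)$. By (F1), $d_T(z,\xi)\le\pi$. This contradicts $(*)$. ∎

**Lemma 4.4.** *Let $1\ne a\in K_\kappa$. Suppose that $a^\pm$ lie in the closure of a connected set which misses $\partial B$ for every $B\in\kappa$. Then $a$ fixes a point of the tree $\kappa$. In particular, $a^2$ stabilizes a block of $\kappa$.*

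*Proof.* Otherwise take an edge on the axis of $a$ in the tree, with circle $C$. By Lemma 3.4(a), $a^+$ and $a^-$ lie in the closures of opposite sides of $C$. Neither lies on $C$, since then (F3) would give a power of $a$ stabilizing a block. So the connected set meets both sides of $C$, a contradiction. ∎

**Lemma 4.5.** *(a) For each $r$, the sets $\mathcal N_r(X_\kappa)\cap\mathcal N_r(X_{\kappa'})$, with $\kappa\neq\kappa'$, have uniformly bounded diameter. The sets $\Lambda_\kappa$ are pairwise disjoint.*

*(b) Two distinct points at finite Tits distance lie in a common $\Lambda_\kappa$.*

*(c) There is $R'$ such that every line with both endpoints in $\Lambda_\kappa$ lies in $\mathcal N_{R'}(X_\kappa)$.*

*Proof.* (a) An unbounded intersection gives $1\ne a\in K_\kappa\cap K_{\kappa'}$. Apply Lemma 4.4 with the connected set $\bigcup_{B'\in\kappa'}\partial B'$, and then symmetrically. We find that $a^2$ stabilizes a block in each cluster, contrary to Lemma 3.4(b). Uniformity follows from local finiteness. Disjointness follows because rays from $X_\kappa$ to $\Lambda_\kappa$ lie in $\mathcal N_R(X_\kappa)$.

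For (b) and (c), fix $r_1$ much larger than the bound in (a) for $r=2$. A *patch* is a map from a Euclidean disc of radius $r_0$ to $X$ that distorts distances by at most $1/r_0$. Its *core* is the image of the concentric disc of radius $r_1$. By compactness, if $r_0$ is large enough then every core lies within distance 1 of a flat, and hence of some $X_\kappa$. By (a), this $\kappa$ is unique, and cores at Hausdorff distance at most 1 have the same $\kappa$.

(b) By disjointness we may assume $0<\angle(\alpha,\beta)<\pi$. For large $r$ and $y\in\Omega_r$, the map $\Phi_y$ restricts to a patch centred at $(r,r)$. Its cluster is a locally constant function of $y$. So the rays from $y$ to $\alpha$ and to $\beta$ stay a bounded distance from a single $X_\kappa$.

(c) By Lemma 4.3, the line is parallel to a line in $\mathcal N_R(X_\kappa)$. Suppose the flat strip between them has width at least $2r_0$. Then all discs of radius $r_0$ in the strip have the same cluster, which is $\kappa$ by (a). The bound follows. ∎

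We use two criteria. A convergence action on a perfect metrizable compactum which is cocompact on pairs of distinct points is geometrically finite [Ge]. A geometrically finite action with finitely generated parabolic stabilizers makes the group hyperbolic relative to these stabilizers, with the given space as Bowditch boundary [Ya].

**Theorem 4.6.** *Suppose $G$ is one-ended. Let $q:Z\to M$ collapse each continuum $\Lambda_\kappa$ to a point. Either $M$ is a point and $G=K_\kappa$, or $G$ is hyperbolic relative to the groups $K_\kappa$, with Bowditch boundary $M$.*

*Proof.* Let $x_n,y_n\in X_{\kappa_n}$ converge to $\xi,\eta$, where the $\kappa_n$ are distinct. By local finiteness and Lemma 4.3, the segments $[x_n,y_n]$ leave every compact set. So $q\xi=q\eta$, by (F1) and Lemma 4.5(b). Thus the decomposition is upper semicontinuous, and $M$ is a metrizable continuum. Assume it is not a point. The action on $M$ is a convergence action, by (F2) and Lemma 4.5(b).

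Fix $t_0$ large compared with the bound in Lemma 4.5(a) for $r=R'+1$. Call a line $\gamma$ *transitional* if $\gamma[-t_0,t_0]$ does not lie in the open $(R'+1)$-neighbourhood of any $X_\kappa$. This is a closed condition. By Lemma 4.5(c), the endpoints of a transitional line have distinct images in $M$.

Conversely, two points with distinct images are joined by a line. Some parametrization of this line is transitional, since otherwise the whole line would stay near one $X_\kappa$. The transitional lines form a cocompact set, so $G$ is cocompact on pairs in $M$.

By (F2), the limit set of $K_\kappa$ in $M$ is the single point $q(\Lambda_\kappa)$. So this point is parabolic, with stabilizer $K_\kappa$. Conversely, a parabolic element $a$ has $q(a^+)=q(a^-)$, so its fixed point is some $q(\Lambda_\kappa)$. ∎

## 5. Planar Bowditch boundaries

In a Peano continuum $M$ without cut points, the *valence* of $x$ is the number of ends of $M-x$. A cut pair is *exact* if the valence of each of its points equals the number of complementary components. If $M$ is a Bowditch boundary and has a conical local cut point, then it has an exact cut pair [HH, §4].

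**Proposition 5.1.** *Let $\Gamma$ be finitely generated, torsion-free, and hyperbolic relative to virtually abelian subgroups $\Gamma_1,\dots,\Gamma_k$ of rank 1 or 2. Suppose its Bowditch boundary $M$ is a nondegenerate planar Peano continuum without cut points, which is a circle or has no exact cut pair.*

*(a) Some normal subgroup $\Gamma^0$ of finite index is isomorphic to a Kleinian group, with the same parabolic elements.*

*(b) There are finite-index subgroups $\dot\Gamma_i\le\Gamma_i$ with the following property. For any finite-index normal subgroups $N_i\trianglelefteq\Gamma_i$ with $N_i\le\dot\Gamma_i$, there is a finite-index normal subgroup $L\trianglelefteq\Gamma$ with $L\le\Gamma^0$ and $L\cap\Gamma_i=N_i$ for all $i$.*

*Proof.* We use the following fact. In a virtually compact special, relatively hyperbolic group, any sufficiently deep finite-index normal subgroups of the peripheral subgroups are the intersections with one finite-index normal subgroup. Indeed, the corresponding Dehn filling is virtually special ([Wi]; [Ei, Theorem 2]), hence residually finite. The finite peripheral quotients embed in it [Os].

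If $M$ is a circle, then $\Gamma$ is Fuchsian [CJ, Ga] and both claims follow. If $M=S^2$, put $\hat\Gamma=\Gamma$ and $S=M$, and go to Step 5. In the remaining case we enlarge $\Gamma$ by reflections.

*Step 1. Faces.* Suppose $M$ has a cut pair. Its points are not conical, so they are parabolic. The valence of a parabolic point is the number of ends of its stabilizer, which is at most 2. So the pair is exact, a contradiction. Thus $M$ has no cut pair.

The components of $S^2-M$, called *faces*, form a null family of Jordan domains [Wh]. Every homeomorphism of $M$ extends to $S^2$ (Adkisson's theorem; see [RT]). So $\Gamma$ permutes the faces through their boundaries. Two face boundaries share at most one point, since two common points would form a cut pair. If they share a point, we say that the faces *touch*.

No conical point $x$ lies on two faces. Otherwise choose $\gamma_n$ with $\gamma_nx\to a$ and $\gamma_n\to b\ne a$ on $M-x$. The images of both faces have diameter bounded below. So they are constant along a subsequence, and both boundaries contain $a$ and $b$.

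A point on three faces has valence at least 3. Hence **every point lies on at most two faces**.

The action on a Bowditch boundary is cocompact on pairs, and only finitely many faces are large. So there are finitely many orbits of faces, and $\mathrm{Stab}(D)$ is cocompact on pairs in $\partial D$. By [Ge], $\mathrm{Stab}(D)$ is relatively quasiconvex with limit set $\partial D$. It contains a subgroup of index at most 2 in the stabilizer of each parabolic point on $\partial D$. Such a *full* relatively quasiconvex subgroup acts cocompactly on the complement $M-\partial D$ of its limit set [GP, Theorem B].

*Step 2. A sphere.* For each face $D$, choose an involution $r_D$ of $S^2$ that fixes $\partial D$ pointwise and exchanges its sides. Let $W=\ast_D\langle r_D\rangle$ and $\hat\Gamma=W\rtimes\Gamma$, where $\Gamma$ permutes the generators. For $x\in M$, put $W_x=\langle r_D:x\in\partial D\rangle$. By induction on word length, $wx=w'x'$ holds exactly when $x=x'$ and $w^{-1}w'\in W_x$.

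For a reduced word $w=r_{D_1}\cdots r_{D_j}$, put $\Delta_w=r_{D_1}\cdots r_{D_{j-1}}\bar D_j$. Abbreviate $\Delta_{r_D}$ to $\Delta_D$. For an infinite reduced word $\omega$, let $\Delta_\omega$ be the intersection of the nested discs of its prefixes. Every point of $S^2$ lies in a *tile* $wM$ or in some $\Delta_\omega$.

The set $\Delta_\omega$ meets a tile only if $\omega$ eventually alternates between two touching faces. In that case it contains exactly one point of the union of the tiles. It meets exactly one other $\Delta_{\omega'}$, and only in that point. The remaining sets $\Delta_\omega$ are disjoint from all the others. Decompose $S^2$ into these unions $\Delta_\omega\cup\Delta_{\omega'}$, the remaining sets $\Delta_\omega$, and singletons. The elements of this decomposition are nonseparating continua.

Any sequence of distinct reduced words, finite or infinite, has a subsequence of one of two types:

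- (I) the words agree with a fixed infinite word $\omega$ on longer and longer prefixes;
- (II) they have prefixes $ur_{D_n}$, with $u$ fixed and the $D_n$ distinct.

In type (I), the corresponding sets accumulate inside $\Delta_\omega$. In type (II), their diameters tend to zero. Hence the decomposition is upper semicontinuous, and by Moore's theorem the quotient $S$ is a 2-sphere. Moreover, the images of the discs $\Delta_w$ form a null family in $S$. We keep the notation $\Delta_w$ for these images, and write $[\omega]$ for the image of $\Delta_\omega$.

The tiles embed in $S$, and $W$ acts on $S$ by homeomorphisms. Let $\gamma\in\Gamma$ act by
$$wx\mapsto(\gamma w\gamma^{-1})\gamma x,\qquad[\omega]\mapsto[\gamma\omega\gamma^{-1}].$$
This map permutes the sets $\Delta_w$. To check continuity along $x_n\to x$, consider words representing the $x_n$. If they are constant, continuity is clear. In type (I), $x=[\omega]$ and $\gamma x_n\to\gamma[\omega]$. In type (II), nullity lets us replace $x_n$ by points of $u\,\partial D_n\subset uM$. So $\hat\Gamma$ acts on $S$ by homeomorphisms.

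*Step 3. This is a convergence action.* First let $\gamma_n\in\Gamma$ converge to $a$ locally uniformly on $M-b$, and let $x_n\to x\ne b$ in $S$. We show that $\gamma_nx_n\to a$, passing to subsequences freely.

Suppose the words for $x_n$ and $\gamma_nx_n$ have constant first letters $r_D$ and $r_{D'}$. Then $\gamma_nD=D'$, so $b\in\partial D$ and $a\in\partial D'$. We may therefore replace $x_n$ by $r_Dx_n$, deleting the first letter. This cannot go on forever, since then $x=[\omega]$ with every letter of $\omega$ fixing $b$, and so $x=b$.

The case $x_n\in M$ is clear. So assume $x_n\in\Delta_{D_n}$, where the $D_n$ are distinct or the $\gamma_nD_n$ are distinct. If the $D_n$ are distinct, then $\partial D_n\to x$, so $\gamma_n\partial D_n\to a$. If $D_n=D$ is constant, then $\gamma_ny\to a$ for $y\in\partial D-b$. In both cases the sets $\gamma_n\Delta_{D_n}$ shrink to $a$, as required.

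Now take distinct elements $g_n=w_n\gamma_n\in\hat\Gamma$. For a reduced factorization $w_n=u_nr_{D_n}v_n$, put $u_n'=\gamma_n^{-1}v_n^{-1}r_{D_n}\gamma_n$. Then
$$g_n(S-\Delta_{u_n'})\subset\Delta_{u_nr_{D_n}},\qquad g_n=u_n\gamma_nu_n'^{-1}.$$
If the words $u_nr_{D_n}$ are distinct and the words $u_n'$ are distinct, nullity gives a collapsing subsequence. This covers the case of unbounded lengths.

If the lengths are bounded, either $w_n$ is constant along a subsequence, or we can factor with $u_n$ constant and the $D_n$ distinct. In the cases not yet covered, $g_n=u\gamma_nu'^{-1}$ with $u,u'$ fixed, and the first part applies.

*Step 4. The action is geometrically finite.* Conical points of $M$ remain conical. A parabolic point $p\in M$ has virtually abelian stabilizer $W_p\rtimes\Gamma_p$. Let $A\subset M-p$ be compact with $\Gamma_pA=M-p$. Add to $A$ all $\Delta_D$ such that $\partial D$ meets $A$ and misses $p$. The result is compact, and its translates under $W_p\rtimes\Gamma_p$ cover $S-p$. So $p$ is bounded parabolic.

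There is $\epsilon>0$ such that each of the following pairs can be moved at least $\epsilon$ apart by $\Gamma$:

- (i) $\Delta_D$ and $\Delta_{D'}$, when $\partial D\cap\partial D'=\emptyset$;
- (ii) $\Delta_{D'}$ and $r_D\Delta_{D''}$, when $D'\ne D''$ both touch $D$.

Case (i) follows from nullity and the cocompactness of $\mathrm{Stab}(D)$ on $M-\partial D$. In case (ii) the two touching points are distinct. Move them a definite distance apart, which puts $D$ in a finite set. The two sets lie on opposite sides of $\partial D$, meet it only in these points, and range over null families. So their distance is bounded below.

Suppose $[\omega]$ lies in no tile. Then $\omega$ has infinitely many subwords $r_Dr_{D'}$ as in (i), or $r_{D'}r_Dr_{D''}$ as in (ii). Let $w$ be the prefix ending with the first letter of such a subword. Then $w^{-1}$ moves $M$ into the first set of the pair and $[\omega]$ into the second. This gives distinct $g_n$ with $d(g_nM,g_n[\omega])\ge\epsilon$, so $[\omega]$ is conical.

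*Step 5.* Let $\hat\Gamma^0$ consist of the orientation-preserving elements whose $W$-part has even length. It is torsion-free and normal of finite index. Its maximal parabolic subgroups are virtually abelian fundamental groups of closed orientable surfaces, so they are $\mathbb Z^2$. Its Bowditch boundary is $S$. **By [OA] and [GMS], $\hat\Gamma^0$ is Kleinian.**

By Thurston's hyperbolization theorem, we may take this Kleinian group to be geometrically finite with only rank-two cusps. Its limit set is then a sphere, so it is a lattice. Now $\Gamma^0=\Gamma\cap\hat\Gamma^0$ satisfies (a).

For (b) we may assume $k\geq1$. Then $\hat\Gamma$ is virtually compact special [Wi, Theorem 17.14]. The fixed points $p_i$ of the $\Gamma_i$ represent the distinct $\hat\Gamma$-orbits of parabolic points. A sufficiently deep $N_i$ centralizes $W_{p_i}$. Apply the fact at the start of the proof to the subgroups $V_i\times N_i\trianglelefteq W_{p_i}\rtimes\Gamma_i$, where $V_i$ is a deep characteristic finite-index subgroup of $W_{p_i}$. Then intersect with $\Gamma^0$. ∎

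## 6. A decomposition of $G$

In §§6–7, $G$ is one-ended. If some thick block has $\partial Y=S^1$, then its boundary is $S^2=Z$. It is then the only block, and by Proposition 3.2 and [CJ, Ga], $G$ is virtually the group of a circle bundle over a closed surface. So we assume that every such $\partial Y$ is a Cantor set.

### The JSJ tree

Let $M$ be as in Theorem 4.6. Let $T$ be the JSJ tree of cylinders for splittings over elementary subgroups, relative to the $K_\kappa$. If $M$ is a point, let $T$ be a single elementary vertex. We use the following properties ([GL, HH]; see the summary in [HW, §2]).

- $T$ is minimal, cocompact and bipartite, with infinite edge groups.
- The *elementary* vertices have pairwise distinct stabilizers. Each is a maximal cyclic loxodromic subgroup or some $K_\kappa$.
- Each other vertex $v$ has a non-elementary, relatively quasiconvex stabilizer $G_v$. It is hyperbolic relative to the nontrivial groups $G_v\cap K_\kappa$ and the incident loxodromic edge groups. The corresponding Bowditch boundary $M_v$ is obtained from the limit set $\Lambda G_v\subset M$ by identifying the two limit points of each incident loxodromic edge group.
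- If $v$ is quadratically hanging, $M_v$ is a circle. Otherwise $G_v$ has no elementary splitting relative to this structure. In all cases $M_v$ is a Peano continuum without cut points, which is a circle or has no exact cut pair.

A map is *monotone* if its fibres are connected.

**Lemma 6.1.** *For non-elementary $v$, the map $\Lambda G_v\to M_v$ extends to a monotone $G_v$-equivariant map $M\to M_v$. The space $M_v$ is planar.*

*Proof.* Using a partition of unity and barycentres, choose a continuous equivariant map $\psi:X\to T$ that sends compact sets into finite subtrees. It is onto by minimality.

For an edge $e=[v,u]$, let $T_e\ni u$ and $T_e'\ni v$ be the closed half-trees bounded by its midpoint. Let $M_e,M_e'\subset M$ be the images under $q$ of the limit sets of $\psi^{-1}T_e$ and $\psi^{-1}T_e'$. The preimage of the midpoint is the *wall* of $e$. By (F3), $G_e$ acts cocompactly on the wall, and $G_v$ acts cocompactly on $\psi^{-1}(\bigcap_eT_e')$. Following a ray gives
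$$M=M_e\cup M_e',\qquad M=\Lambda G_v\cup\bigcup_eM_e.$$

*We have $M_e\cap M_e'=\Lambda G_e$.* Let $x_n\to\xi$ and $y_n\to\eta$ lie on opposite sides of the wall, with $q\xi=q\eta$. We can arrange that $\xi=\eta$. Indeed, otherwise both lie in some $\Lambda_\kappa$, and $K_\kappa$ fixes a vertex. We may then replace the sequence on the side of that vertex by a sequence in a $K_\kappa$-orbit over it. Now the segments $[x_n,y_n]$ leave every compact set and cross the wall. So $q\xi\in\Lambda G_e$, by (F1) and Lemma 4.5(b).

Distinct maximal elementary subgroups have disjoint limit sets. Hence the sets $M_e$, for $e$ at $v$, are pairwise disjoint.

*Each $M_e$ is connected.* Since $M$ is a continuum, every component of $M_e$ meets $\Lambda G_e$. If there were two components, $G_e$ would be loxodromic and would preserve each of them. By north–south dynamics both would be points. But $T_e$ contains a non-elementary vertex, so $M_e$ is infinite.

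*The $M_e$ form a null family.* Let $x_n,y_n\in\psi^{-1}T_{e_n}$ converge to $\xi,\eta$, where the $e_n$ are distinct. Segments from a fixed point over $v$ to $x_n$ and $y_n$ cross the wall of $e_n$. The walls leave every compact set, so the crossing points also converge to $\xi,\eta$. Each wall is uniformly close to the set $X_\kappa$, or to an axis, associated with its elementary vertex. These are distinct members of a locally finite, uniformly quasiconvex family. So $q\xi=q\eta$, again by (F1) and Lemma 4.5(b).

Collapsing the sets $M_e$ gives the required map. Its composite $q_v:Z\to M_v$ with $q$ is monotone.

Finally, collapse the fibres of $q_v$ inside $S^2$. By Moore's theorem, a monotone image of $S^2$ is a Peano continuum whose nondegenerate cyclic elements are spheres [Wh, Chapter IX]. Since $M_v$ has no cut point, it lies in one of these spheres. ∎

**Lemma 6.2.** *Let $v$ be non-elementary, and suppose $E=G_v\cap K_\kappa\ne1$.*

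*(a) For each $1\ne a\in E$ there is a connected set $J_{v,a}\subset Z-\Lambda_\kappa$ with closure $J_{v,a}\cup\{a^\pm\}$. If $v\ne v'$ are adjacent to a vertex with stabilizer $K_\kappa$, then $J_{v,a}\cap J_{v',a'}=\emptyset$.*

*(b) $E$ is virtually abelian of rank 1 or 2, and fixes a point of the tree $\kappa$.*

*Proof.* (a) Let $p=q_v(\Lambda_\kappa)$. The set $\Omega=q_v^{-1}(M_v-p)$ is connected and misses $\Lambda_\kappa$. Choose a path $c$ in $M_v-p$ from some point $x$ to $ax$, and put
$$J_{v,a}=\bigcup_{n\in\mathbb Z}a^nq_v^{-1}(c).$$
This set is connected. The continuum $q_v^{-1}(c)$ is at infinite Tits distance from $a^\pm$, so (F2) gives the closure. Let $e,e'$ be the two edges in the last assertion. Then $q(J_{v,a})$ misses $M_e$, whereas $q(J_{v',a'})\subset M_{e'}'\subset M_e$.

(b) The group $E$ acts properly and cocompactly on the connected space $M_v-p$, so it is finitely generated. By Lemma 4.4 each of its elements fixes a point of $\kappa$. Hence $E$ does too.

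If $E$ preserves an edge or a lonely block, it stabilizes a round circle and we are done. Suppose $E$ preserves a thick block. Then $\Omega$ lies in a lune, with boundary $C$ say, and $a^\pm\in C$ for all $1\neq a\in E$. If all these elements are vertical, then $E$ is cyclic. If $a$ is not vertical, then $C$ is the only round circle of the block through $a^\pm$. Applying this to the conjugates of $a$ shows that $E$ stabilizes $C$. ∎

Thus **Proposition 5.1 applies to every non-elementary $G_v$.**

### Refining the tree

The *slope* of a cyclic group $\langle a\rangle$ is the pair $\{a^\pm\}$. The slope of a thick block is its pair of poles.

Let $u$ be a vertex of $T$ with stabilizer $K_\kappa$, and let $e$ be an edge at $u$. By Lemma 6.2(b), the limit set of $G_e$ in $Z$ lies on a round circle of a block of $\kappa$. Call $e$ *vertical* if $G_e$ is cyclic and has the slope of a thick block. Otherwise the round circle containing this limit set is unique, and we call it $C_e$.

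*Mark* the circles $C_e$, the circles of the edges of $\kappa$, and the circle of $\kappa$ if it is a lonely block. Marked circles are periodic. The only case needing comment is that of a cyclic $G_e$ with $C_e$ in a thick block. There $\mathrm{Stab}(C_e)$ contains both $G_e$ and $f$.

Replace $u$ by the tree whose vertices are the thick blocks and the marked circles of $\kappa$, with edges given by inclusion. Attach each vertical edge $e$ to its thick block, and each other edge $e$ to $C_e$. Doing this at every such $u$ gives a cocompact $G$-tree $\hat T$.

**Lemma 6.3.** *At a marked circle $C$, the number of rank-two edges of $\hat T$ plus the number of slopes of cyclic edges is at most 2.*

*Proof.* Each item being counted supplies a chord of $C$ with antipodal ends. A thick block supplies an open meridian. A slope of cyclic edges supplies a set $J_{v,a}$. A rank-two edge of $T$ supplies a set $J_{v,a}$, with infinitely many choices of slope. Three items would give three pairwise disjoint chords with distinct slopes, hence with pairwise linked ends. This contradicts (F5). ∎

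The next lemma is in the spirit of [Ot].

**Lemma 6.4.** *Let $P$ be a thick block in $\hat T$, with stabilizer $H$. There is a finite-index normal subgroup $H^0=\pi_1\Sigma\times\langle f\rangle$, where $\Sigma$ is a compact orientable hyperbolic surface, with the following properties. The $H^0$-orbits of marked circles of $P$ correspond to distinct boundary tori of $\Sigma\times S^1$, which carry their stabilizers. If $P$ has a vertical edge, there is at least one further boundary torus.*

*Proof.* The group $H/\langle f\rangle$ is virtually free. So $H$ has a finite-index normal subgroup $\Pi\times\langle f\rangle$ with $\Pi$ free. The marked circles correspond to finitely many conjugacy classes of maximal cyclic subgroups $\langle c_j\rangle\le\Pi$.

As in Lemma 6.3, each marked circle of $P$ has a chord that is disjoint from $\partial P$ and has nonvertical slope. This chord lies in a lune, whose boundary must be that circle. So marked circles correspond to gaps.

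The Bowditch boundary $M'$ of $(\Pi,\{\langle c_j\rangle\})$ is obtained from $\partial Y$ by identifying the two endpoints of each marked gap. It therefore embeds in the circle obtained from $S^1$ by collapsing the closures of these gaps. So $M'$ is that whole circle, or is totally disconnected.

In the first case, by [CJ, Ga], $\Pi$ is the group of a compact surface whose boundary curves are the $c_j$. We pass to a further normal subgroup to make the surface orientable. In this case every gap is marked, so every lune contains a chord of nonvertical slope. A vertical edge would give a chord between the poles in some lune, disjoint from the chord already there. This contradicts (F5).

In the second case, take a Grushko decomposition of $\Pi$ relative to the $c_j$. A noncyclic, relatively indecomposable factor has connected Bowditch boundary [Bo], and this would be a nondegenerate continuum in $M'$. So suitable conjugates of the $c_j$ form part of a basis of $\Pi$. Take $\Sigma$ to be a disc with one hole for each basis element. Its outer boundary is unmarked. ∎

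## 7. Assembling the manifold

Call a finite-index subgroup $L$ of a vertex group of $\hat T$ *good* if the following holds. It is the group of a compact aspherical 3-manifold whose boundary contains disjoint $\pi_1$-injective annuli and tori, one for each $L$-orbit of incident edges $e$, carrying the groups $L\cap G_e$. We choose good subgroups that agree across all edges.

**Edge subgroups.** For each slope $s$ of a thick block or cyclic edge of $\hat T$, define $\langle z_s\rangle$ as follows.

- For the slope of a thick block, it is $\langle f\rangle$.
- For the slope of a loxodromic vertex, it is the vertex group.
- Otherwise $s$ lies on a unique marked circle $C$, and $\langle z_s\rangle$ is the subgroup of $A_C$ in that direction.

These choices are equivariant.

By Lemma 6.3, at most two slopes of adjacent blocks and cyclic edges occur at a marked circle $C$. Choose a $\mathrm{Stab}(C)$-invariant lattice $U_C\le A_C$ whose subgroup in each such direction $s$ is $\langle z_s\rangle$. With two slopes, take $\langle z_s,z_{s'}\rangle$. With one slope, add an invariant complementary cyclic group, which exists by Maschke's theorem. With none, take $A_C$. Make these choices equivariantly.

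Let $n$ be sufficiently divisible. Put $N_e=\langle z_s^n\rangle$ for a cyclic edge of slope $s$, and $N_e=nU_C$ for a rank-two edge at $C$. Then $N_e$ is normal and of finite index in $G_e$.

**Lemma 7.1.** *Every vertex group $G_v$ of $\hat T$ has a good normal subgroup $L_v$ with $L_v\cap G_e=N_e$ for all incident edges $e$.*

*Proof.* *Non-elementary vertices.* The incident edge groups are distinct maximal parabolic subgroups of $G_v$. Proposition 5.1 gives a Kleinian group $L_v$ with the required intersections. A relative compact core [Mc] shows that it is good.

*Loxodromic vertices.* Take $\langle z_s^n\rangle$, and a solid torus with parallel longitudinal annuli.

*Marked circles.* Take $nU_C$ and $T^2\times[0,1]$. By Lemma 6.3, each rank-two edge and each slope of cyclic edges can be given its own boundary torus. The element $z_s^n$ is primitive in $nU_C$, so the cyclic edges of slope $s$ are represented by parallel annuli.

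*Thick blocks.* Use Lemma 6.4. For a marked, oriented boundary curve $c$ of $\Sigma$, the prescribed subgroup has the form $\langle f^n,c^{d_c}f^{j_c}\rangle$, with $d_c\ge4$ when $n$ is large. For unmarked curves put $d_c=4$ and $j_c=0$.

Capping each $c$ with a cone point of order $d_c$ gives a hyperbolic orbifold. Hence there is a finite cover $\Sigma'\to\Sigma$ of positive genus in which every curve over $c$ has degree exactly $d_c$. Take a further connected cover $\Sigma''\to\Sigma'$ of degree $n$ that is trivial over the boundary.

Assign $j_c$ to every boundary curve of $\Sigma''$ over $c$. The assigned numbers sum to $0$ modulo $n$. So they are the values of a homomorphism $\chi:\pi_1\Sigma''\to\mathbb Z/n$. The group
$$\{gf^i: g\in\pi_1\Sigma'',\ i\equiv\chi(g)\bmod n\}$$
meets $\langle f\rangle$ in $\langle f^n\rangle$, and meets the stabilizer of every marked circle $C$ in $nU_C$. By equivariance, the same holds for its normal core $L_v$ in $H$.

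The corresponding cover of $\Sigma\times S^1$ is a circle bundle with fibre $f^n$. Represent the vertical edges by disjoint fibred annuli in an unmarked boundary torus. ∎

Choose the $L_v$ equivariantly. Then $G$ maps onto the fundamental group of the finite graph of finite groups $G_v/L_v$ and $G_e/N_e$, which is virtually free. Let $G'$ be the preimage of a free normal subgroup of finite index. Its vertex and edge stabilizers in $\hat T$ are exactly the groups $L_v$ and $N_e$.

Every isomorphism between the fundamental groups of two annuli, or of two tori, is induced by a homeomorphism. So we may glue the manifolds of Lemma 7.1 according to the finite graph $\hat T/G'$. The result is a compact 3-manifold with fundamental group $G'$. It is aspherical, because the pieces and the gluing surfaces are aspherical and the inclusions are $\pi_1$-injective.

This proves (1)⇒(2) for one-ended torsion-free groups.

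## 8. Proofs of Theorem A and Corollary B

The implication (3)⇒(1) is trivial.

**(2)⇒(3).** We adapt Bestvina's argument [Be, Theorem 2.8] to manifolds with boundary. Passing to a finite-index subgroup, let $G=\pi_1N$ with $N$ a compact aspherical 3-manifold. Let $Z$ be any CAT(0) boundary of $G$. It is finite-dimensional [Sw]. By boundary swapping [Be, GM], $Y=\tilde N\cup Z$ is a compact absolute retract in which $Z$ is a $\mathcal Z$-set.

Put $U=\operatorname{int}\tilde N$ and $B=Y-U$. For every open $V\subset Y$, the inclusions $V\cap U\subset V\cap\tilde N\subset V$ are homotopy equivalences. With $\mathbb Z/2$ coefficients, Poincaré duality in $V\cap U$ therefore gives an exact sequence of Borel–Moore homology groups
$$\cdots\to H_k^{BM}(V)\to H^{3-k}(V)\to H_{k-1}^{BM}(V\cap B)\to H_{k-1}^{BM}(V)\to\cdots.$$

Pass to the limit over neighbourhoods $V$ of a point $b\in B$. The outer terms become $H_*(Y,Y-b)=0$. The second term becomes $\mathbb Z/2$ for $k=3$ and vanishes otherwise, by local contractibility. So the local homology sheaf of $B$ is the constant sheaf $\mathbb Z/2$ in degree 2.

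A second countable homology 2-manifold is a surface [Br, V.16.32]. Taking $V=Y$ shows that $B$ has the homology of $S^2$. Hence $Z\subset B\cong S^2$. If $N$ is closed, then $Z=B$.

**(1)⇒(2).** Pass to a torsion-free subgroup of finite index. Write it as $G_1*\cdots*G_k*F$, with $F$ free and each $G_i$ one-ended. By the convex splitting theorem [HR], each $G_i$ acts geometrically on a closed convex subset of $X$, so it has a planar boundary. By §7, it has a finite-index normal subgroup $G_i'=\pi_1N_i$, with $N_i$ a compact aspherical 3-manifold.

If some $N_i$ is closed, then $Z$ contains a 2-sphere. So $Z=S^2$, the group is one-ended, and we are done.

Otherwise, consider the kernel of the map to $\prod G_i/G_i'$. It is a free product of finitely many copies of the $G_i'$ and a finitely generated free group. So it is the group of a boundary connected sum of copies of the $N_i$ and a handlebody, which is aspherical. ∎

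**Proof of Corollary B.** Such a group is torsion-free, and its boundary is $S^2$ [Be, Theorem 2.8 and Remark 2.9]. By Theorem A it is virtually the group of a compact aspherical 3-manifold. This manifold is closed, because the cohomological dimension is 3. By geometrization, a torsion-free group containing a closed aspherical 3-manifold group with finite index is itself such a group [GMW]. ∎
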